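\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ba}{\mathbb{B}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\Es}{Es}
\DeclareMathOperator{\Piv}{Piv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hm}{hm}
\newcommand{\step}[1]{\smallskip\noindent{\em #1}\quad}

\begin{document}

\title[Re-grafting in dimensions two and three]{Root growth with re-grafting in dimensions two and three: the scaling limit of the Aldous--Broder chain}
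\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Aldous--Broder chain is the Markov chain on rooted spanning trees that records the edge by which a random walk last left each vertex. On the complete graph and on other high-dimensional graphs it re-scales to root growth with re-grafting, a process of real trees with Poisson cuts. We construct its scaling limit on the two- and three-dimensional torus. The whole tree, with its intrinsic metric, its mass measure and its embedding, converges in the Skorohod topology to a stationary Markov process of compact real trees. The root of the limit moves as a Brownian motion, and no other randomness survives: the present tree is a function of any earlier tree and the intervening Brownian increments. The chain started from a single vertex also converges, and its limit approaches the stationary process.
\end{abstract}
\maketitle
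\tableofcontents

\section{Motivation and background}

Let a simple random walk run on a finite connected regular graph. At every vertex except the current position, keep an arrow along the edge by which the walk last left that vertex. The arrows form a spanning tree rooted at the walker. When the walker steps from $\rho$ to $v$, the tree changes as follows:
\begin{itemize}
\item The arrow out of $v$ is erased, which prunes off the subtree above $v$.
\item An arrow from $\rho$ to $v$ is added.
\item The vertex $v$ becomes the root.
\end{itemize}
This is the {\em Aldous--Broder chain} \cite{Ald,Bro}. Its stationary law is that of a uniform spanning tree with an independent uniform root.

Evans, Pitman and Winter \cite{EPW} showed that on the complete graph the chain has a scaling limit in the space of rooted compact $\R$-trees. In that limit, {\em root growth with re-grafting}, the root grows at unit speed, while a Poisson process of cuts detaches subtrees and moves them to the root. Angtuncio Hern\'andez, Berzunza Ojeda and Winter \cite{ABW} obtained the same limit on a class of high-dimensional regular graphs. For the length of one branch this universality is due to Schweinsberg \cite{Schw}, and for the stationary tree see \cite{PR,ANS}.

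Poisson cuts appear in high dimensions because the walk forgets its position between long-range self-intersections. In dimensions two and three it does not. There the static picture is well developed: scaling limits of the uniform spanning tree were constructed for $\Z^2$ in \cite{Sch,LSW,BCK,HS} and for $\Z^3$ in \cite{Koz,ACHS}. We know of no corresponding result for the dynamics. Our objective is to provide one. The limit on the torus, made precise in Theorem~\ref{T:main}, behaves as follows:
\begin{itemize}
\item The state is a compact $\R$-tree mapped into the torus. The length of a branch is a multiple of its Minkowski content.
\item The root moves as a Brownian motion.
\item When the root runs into a branch, the subtree above the point of contact is pruned off and re-grafted at the root.
\item The Brownian motion is the only source of randomness.
\end{itemize}

This description is not a construction, because the root meets the tree infinitely often in every interval of time. On the lattice, moreover, the outcome depends on exact coincidences that the limiting path does not record. For a single branch, which is a loop-erased walk, the question of whether these coincidences matter was raised in \cite{LSW}; see also \cite{Koz,Zhan}. Joint convergence in law of a planar walk and its loop-erasure is proved in \cite{BS}, and the Brownian trace is decomposed into a simple path and loops in \cite{SS}; see also \cite{CLS}. As a first ingredient we need one branch to converge in probability, and we give a complete proof of this. Three further things are then required. We must recover the entire metric tree from the branches that start at fixed times, control the tree at all times simultaneously, and show that the macroscopic tree retains enough information for the limit to be Markov.

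An exact formula for two branches (Lemma~\ref{L:two}) is behind both the first ingredient and the Markov property. We also use several ideas from elsewhere: Nummelin splitting \cite{Num}, the straight runs of Aizenman and Burchard \cite{AB}, and Schramm's arguments with quasi-loops and nets \cite{Sch}. Comparing loop-erased walks by a sequence of local replacements is Kozma's strategy \cite{Koz}, although his comparison is in law and ours is along one path. Loop-erasure relative to a subset of the states is studied in \cite{Cao}. The results on the length of a single loop-erased walk that we take from the literature are stated at the start of Section~\ref{S:fixed}.

The paper is arranged as follows. Section~\ref{S:main} introduces the state space and states the theorem. Sections~\ref{S:two} and~\ref{S:hit} contain the two-branch formula and some hitting estimates. We treat one branch in Section~\ref{S:one} and the tree at a fixed time in Section~\ref{S:fixed}. Convergence of the process is proved in Section~\ref{S:tight}, and the Markov property and convergence to stationarity in Section~\ref{S:markov}.

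\section{Spatial $\R$-trees and the limit theorem}\label{S:main}

Throughout, $d\in\{2,3\}$ and $M:=\R^d/\Z^d$. We write $|x-y|$ for distance in $M$ and $\Ba(x,r)$ for a closed ball. Unless a parametrization is specified, curves are taken up to increasing re-parametrization, with the Fr\'echet distance.

A {\em spatial tree} is a rooted compact $\R$-tree together with a Borel probability measure and a continuous map $\phi$ into $M$. The distance $\Delta$ between two spatial trees is the infimum of the $\eps$ for which there is a closed correspondence $\Re$ between them with the following properties:
\begin{itemize}
\item $\Re$ contains the pair of roots and has distortion at most $\eps$;
\item $|\phi(x)-\phi'(x')|\le\eps$ for $(x,x')\in\Re$;
\item some coupling of the two measures gives $\Re$ mass at least $1-\eps$.
\end{itemize}
The isomorphism classes form a separable metric space $\bT$, and $\Delta$ dominates the rooted Gromov--Hausdorff distance of \cite{EPW}. A family is relatively compact if the trees are uniformly totally bounded and the maps $\phi$ are equicontinuous; compare \cite[Section 3]{BCK}.

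Let $(X^N_t)_{t\in\R}$ be stationary simple random walk on $V_N:=N^{-1}\Z^d/\Z^d$ with jump rate $dN^2$, and let $(B_t)_{t\in\R}$ be stationary Brownian motion on $M$. We often omit the superscript $N$. Let $T^N_t$ be the Aldous--Broder tree at time $t$. We make it a spatial tree by giving each edge length $N^{-\beta}$, using the uniform measure on $V_N$, and mapping edges linearly into $M$. Here $\beta\in\,]1,5/3]$ is the growth exponent of loop-erased walk, which is $5/4$ when $d=2$.

For $t\ge0$, let $S^N_t$ be the subtree of $T^N_t$ with vertex set $X[0,t]$. This is the chain started from the trivial tree. We disregard its mass by giving it the unit mass at the root.

\begin{theorem}\label{T:main}
There is a c\`adl\`ag $\bT$-valued process $(\cT_t)_{t\ge0}$, with $\cT_t$ a measurable function of $(B_s)_{s\le t}$, such that the following hold for every coupling in which $X^N\to B$ locally uniformly in probability.
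\begin{itemize}
\item[(i)] As $N\to\infty$, $(T^N_t)_{t\ge0}$ converges in probability to $(\cT_t)_{t\ge0}$ in the Skorohod topology.
\item[(ii)] The process $\cT$ is stationary and Markov. In fact, there are measurable maps $\Psi_t$ such that, for all $s,t\ge0$,
\[
\cT_{s+t}=\Psi_t\bigl(\cT_s,(B_{s+u}-B_s)_{0\le u\le t}\bigr)\quad\text{almost surely.}
\]
\item[(iii)] Let $\xi$ be an independent uniform point of $M$. The branch of $T^N_t$ from the vertex nearest $\xi$ to the root converges in probability to a simple curve $\Gamma_t(\xi)$, and its length converges to a constant multiple of the $\beta$-dimensional Minkowski content of that curve. For $s<t$, almost surely, $\Gamma_t(\xi)$ follows $\Gamma_s(\xi)$ up to the first point of $\Gamma_s(\xi)$ in $B[s,t]$, and lies in $B[s,t]$ from then on.
\item[(iv)] The processes $(S^N_t)_{t\ge0}$ also converge in probability in the Skorohod topology, to a process $\mathcal S$. The rooted Gromov--Hausdorff distance between $\mathcal S_t$ and $\cT_t$ tends to $0$ in probability as $t\to\infty$.
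\end{itemize}
\end{theorem}

\noindent{\em Remark}\quad
In particular, the uniform spanning tree of the torus has a scaling limit in $\bT$, and this limit can be generated from a single Brownian path. The maps $\Psi_t$ are defined almost everywhere with respect to the stationary law. We do not claim a Feller property on all of $\bT$.

\smallskip
The {\em stamp} of a vertex is the end of its last visit before the current time. Stamps increase along arrows, and the branch of $T_t$ from $X_s$ is the chronological loop-erasure $\LE(X[s,t])$. We will make repeated use of the following {\em re-grafting rule}. For $s<t$, the branch of $T_t$ from any vertex follows the branch of $T_s$ until it meets $X[s,t]$. From there it follows the last-exit tree of $X[s,t]$.

\section{Two branches of a last-exit tree}\label{S:two}

Consider a Markov chain on a finite set $S$, with transition matrix $p$, that is almost surely absorbed at a state $\partial\notin S$. Its {\em last-exit tree} has an arrow from each visited state to the state that follows the last visit. For $K\subseteq S$, let $G_K$ be the Green function of the chain killed on $K$, and let $h_K(x,y)$ be the probability that the chain from $x$ hits $y$ before $K$. Visits at time $0$ count.

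If $F$ assigns an arrow $u\to F(u)$ to each $u$ in a set $S_F\subseteq S\setminus K$, put
\[
\omega_K(F):=\det\bigl(G_K|_{S_F}\bigr)\prod_{u\in S_F}p(u,F(u)).
\]
Taking a Schur complement shows that, for $F_1\subseteq F$,
\begin{equation}\label{schur}
\omega_K(F)=\omega_K(F_1)\,\omega_{K\cup S_{F_1}}(F\setminus F_1).
\end{equation}
If $\zeta$ is a self-avoiding path from $x$ to $K\cup\{\partial\}$, then $\omega_K(\zeta)$ is the probability that the chain from $x$, stopped on that set, has loop-erasure $\zeta$ \cite[Chapter 9]{LL}.

\begin{lemma}\label{L:two}
Let $F$ be the union of two self-avoiding paths, from $a$ and $x$ to $\partial$, that avoid $K$, first meet at $w\in S$, and coincide after $w$. The probability that the chain from $a$ avoids $K$ and has a last-exit tree containing $F$ is
\[
\omega_K(F)\,h_K(w,x).
\]
\end{lemma}

\begin{proof}
Call the probability $Q_K(a;F)$. If $w=x$, the claim is the formula for one path. If $w=a$, the chain must hit $x$, and the claim follows from the formula for one path and the strong Markov property.

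Otherwise, use induction on the number of arrows. Last visits are ordered along arrows, so the first state of $F$ to be left for good is either $a$ or $x$. Decomposing at that moment gives
\begin{align*}
Q_K(a;F)&=G_K(a,a)\,p(a,F(a))\,Q_{K\cup\{a\}}(F(a);F-a)\\
&\quad+G_K(a,x)\,p(x,F(x))\,Q_{K\cup\{x\}}(F(x);F-x),
\end{align*}
where $F-u$ is $F$ without the arrow out of $u$. Now $G_K(a,x)=h_K(a,x)G_K(x,x)$. By induction and \eqref{schur}, the right side is therefore
\[
\omega_K(F)\bigl[h_{K\cup\{a\}}(w,x)+h_{K\cup\{x\}}(w,a)\,h_K(a,x)\bigr].
\]
The bracket is $h_K(w,x)$, split according to whether $a$ is hit before $x$.
\end{proof}

Thus two distinct branches from nearby points cost a return trip from their meeting point.

\section{Hitting curves in the range of the walk}\label{S:hit}

In this section and the next, $X=X^N$ with $N\le\infty$, where $X^\infty:=B$, and the starting point is arbitrary. The domain $D$ is either a ball of radius $1/4$ or the complement of a closed ball of smaller radius, and $\tau_D$ is its exit time. Constants $c,C$ may depend on $D$ but not on $N$.

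We use the Harnack inequality and two standard consequences of Green function estimates \cite[Chapters 4 and 6]{LL}. Put $g(u):=1\vee u$ if $d=3$ and $g(u):=1+\log^+u$ if $d=2$. If $y$ is in the state space, $c/N\le s\le\rho\le1/10$ and $|x-y|\le\rho$, then
\begin{equation}\label{hit1}
\PP^x\{X\text{ hits }\Ba(y,s)\text{ before leaving }\Ba(y,2\rho)\}
\asymp\frac{g\bigl(\rho/(|x-y|\vee s)\bigr)}{g(\rho/s)}.
\end{equation}
If $d=3$ and $s\ge1/N$, then for all $x$ and $y$,
\begin{equation}\label{hit2}
\PP^x\{X\text{ hits }\Ba(y,s)\text{ before }\tau_D\}\le Cs/|x-y|.
\end{equation}

Loop-erased walk is known to be easy to hit \cite{Koz,SS}. We need this for all curves near the range at once. Say that a curve is {\em thick} at $(x,\rho)$ down to scale $\ell$ if its intersection with $\{2\rho\le|\cdot-x|\le4\rho\}$ carries a probability measure $\mu$ with
\begin{equation}\label{frost}
\mu(\Ba(y,t))\le C(t/\rho)^\alpha\quad\text{for all $y$ and all }t\ge\ell.
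\end{equation}
The constants $\alpha$ and $C$ are those of the next lemma, whose proof adapts \cite{AB}.

\begin{lemma}\label{L:thick}
For each $K$ there are $\lambda<1/100$, $\alpha>d-2$ and $c,C$ with the following property. Let $x\in M$, $\ell>0$ and $1/N\le\ell\le s<r\le1/100$. Outside an event of probability $C(s/r)^K$, every curve from $\Ba(x,s)$ to $\Ba(x,r)^c$ in the $\ell$-neighborhood of $X[0,\tau_D]$ is thick at $(x,\rho)$ down to scale $\ell$ for at least $c\log(r/s)-C$ of the radii $\rho\in\lambda^{\Z}\cap[s,r/5]$.
\end{lemma}

\begin{proof}
If $d=2$, connectedness gives \eqref{frost} with $\alpha=1$. Let $d=3$. Take a large integer $k$, then a much larger integer $b$, and put $\lambda:=1/(b+\frac1{10})$.

A {\em piece} of size $\rho$ is a curve in $\Ba(y,\rho)$ from $y$ to a point $y'$ with $|y-y'|=\rho$. Put $y_0:=y$. As long as $|y_i-y'|\ge\rho/b$, let $y_{i+1}$ be the last point of the piece at distance $\rho/b$ from $y_i$, and define a {\em child} by following the piece from $y_i$ until it has moved $\lambda\rho$. There are at least $b$ children, and they are $(1/b-\lambda)\rho$-separated. Call the piece {\em straight} if it has exactly $b$ children. In that case $|y_i-y|\le i\rho/b$ and $|y_i-y'|\le(b+1-i)\rho/b$, so $y_i$ is within $2\rho/\sqrt b$ of $y+(i/b)(y'-y)$.

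Call $\rho\in\lambda^\Z\cap[bs,r/5]$ {\em bad} if the $\ell$-neighborhood of the range contains a piece of size $\rho$ that starts at distance $3\rho$ from $x$ and begins a line of descent of $n\ge1$ pieces, all of size at least $b\ell$, of which at least $n/2$ are straight.

Suppose $\rho$ is not bad. Take a piece of size $\rho$ in the given curve that starts at distance $3\rho$ from $x$, and split unit mass equally among children until the size falls below $b\ell$. A piece of generation $n$ has mass at most $(b(b+1))^{-n/2}=:\lambda^{\alpha n}$, and $\alpha>1$. Together with the separation, this gives \eqref{frost}.

Let $J$ be the number of radii considered. It remains to bound the probability that $j:=\lceil J/2\rceil$ of them are bad. Fix these radii, in at most $2^J$ ways, and fix the lengths $n_1,\dots,n_j$ of their lines, with sum $n$. For each piece in these lines, of size $\rho'$ say, record whether it is straight and round its endpoints to a grid of mesh $\rho'/b$. There are at most $b^{13n}$ such records.

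For each straight piece, $X$ must visit $k$ balls of radius $C\rho'/\sqrt b$, with centers equally spaced on the recorded segment. Discard the ball, if there is one, whose center is within $\rho'/(3k)$ of the start of the next piece in the line. This leaves $m$ balls $\Ba(x_i,s_i)$, where $(k-1)n/2\le m\le kn$. Two centers from the same line, belonging to pieces of sizes $\rho'\ge\rho''$, are at least $\rho'/(4k)$ apart. Two centers from the lines of radii $\rho>\tilde\rho$ are at least $\rho$ apart. Summing geometric series,
\[
\max_i\sum_{i'\ne i}\frac{C\sqrt{s_is_{i'}}}{|x_i-x_{i'}|}\le \frac{Ck^2}{\sqrt b}\le b^{-1/3}.
\]
Sum over the order in which the balls are visited and apply \eqref{hit2} to each transition. The probability of visiting them all is at most
\[
m\,(\max s_i/\min s_i)^{1/2}\,b^{-(m-1)/3},
\]
and $\max s_i/\min s_i\le\lambda^{-n}r/s$. For large $k$, the sum over records is thus at most $(r/s)^{1/2}b^{-kn/7}$. Summing over the $n_i$ and the radii gives $(r/s)^{1/2}4^Jb^{-kJ/14}$. Since $\lambda^{-J}\ge cr/s$, this is at most $C(s/r)^K$ when $k$ is large.
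\end{proof}

\begin{lemma}\label{L:second}
Let a curve be thick at $(x,\rho)$ down to scale $\ell$, where $\rho\ge C\ell$. Fix $\kappa>0$, and suppose that $1/N\le\eps\le\ell$ and $(\ell/\eps)(\ell/\rho)^{\alpha-d+2}\le1$. Consider a finite family of balls of radius $\kappa\eps$, centered in the state space, such that every point of the curve is within $\ell$ of a center. From any point of $\{2\rho\le|\cdot-x|\le4\rho\}$, the process $X$ hits one of these balls before leaving $\{\rho<|\cdot-x|<5\rho\}$ with probability at least $c$.
\end{lemma}

\begin{proof}
Move the measure in \eqref{frost} to the nearest centers. The resulting measure $\mu$ satisfies
\[
\sup_y\int g\bigl(\rho/(|y-z|\vee\eps)\bigr)\,\mu(dz)\le C+C(\ell/\rho)^\alpha g(\rho/\eps)\le C.
\]
Let $Z$ be the $\mu$-mass of the centers of the balls that are hit before leaving the annulus. By \eqref{hit1} and the Harnack inequality, $\EE Z\ge c/g(\rho/\eps)$ and $\sup_y\EE^yZ\le C/g(\rho/\eps)$. The strong Markov property gives $\EE Z^2\le2(\sup_y\EE^yZ)^2$. Hence $\PP\{Z>0\}\ge c$.
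\end{proof}

Call a lattice path {\em $s$-hittable} if a walk from any vertex within distance $s$ of it hits it before moving $3\sqrt s$ with probability at least $1-1/\log(1/s)$.

\begin{cor}\label{C:hit}
Let $N<\infty$.
\begin{itemize}
\item[(i)] For each $K$ there are $c,C$ such that, for $x\in M$ and $1/N\le s<r\le1/100$, the following holds outside an event of probability $C(s/r)^K$. Every lattice path in $X[0,\tau_D]$ from $\Ba(x,s)$ to $\Ba(x,r)^c$ is hit by an independent walk from any vertex of $\Ba(x,s)$, before that walk leaves $\Ba(x,r)$, with probability at least $1-C(s/r)^c$.
\item[(ii)] Let $I$ be a bounded time interval. The probability that all lattice paths in $X(I)$ of diameter at least $3\sqrt s$ are $s$-hittable tends to $1$ as $s\downarrow0$, uniformly in $N\ge1/s$.
\end{itemize}
\end{cor}

\begin{proof}
For (i), use the two lemmas with $\ell=\eps=1/N$. For (ii), apply (i) with radii $2s$ and $\sqrt s$ at every point of an $s$-net, taking for $D$ the complement of a small ball that $X(I)$ is unlikely to meet.
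\end{proof}

The next lemma is a version of Schramm's quasi-loop estimate.

\begin{lemma}\label{L:quasi}
Fix $t,\delta>0$. Consider the event that $\LE(X[0,t])$ contains vertices $x$ and $y$, in that order, such that $|x-y|\ge\delta$ and $X$ visits $\Ba(x,s)$ between the stamp of $y$ and time $t$. Its probability tends to $0$ as $N\to\infty$ and then $s\downarrow0$.
\end{lemma}

\begin{proof}
Choose $h$ so that, with high probability, $X$ moves less than $\delta/2$ in each subinterval of $[0,t]$ of length $2h$. On the event in question there are then $u<u'$ in $h\Z$ such that $u$ lies between the stamps of $x$ and $y$, and $u'$ lies between the stamp of $y$ and the visit to $\Ba(x,s)$. There are finitely many such pairs, so fix one.

Let $\pi$ be the initial part of $\LE(X[0,u'])$ whose stamps, computed at time $u'$, are less than $u$. It is determined by $X[0,u']$. On our event $\pi$ contains $x$, and during $[u',t]$ the walk comes within $s$ of $\pi$ without hitting it.

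If $\diam\pi<3\sqrt s$, then $X[h,t]$ comes within $4\sqrt s$ of $X_0$. Otherwise $\pi$ is $s$-hittable with high probability, and the walk is then very likely to hit $\pi$ before moving $3\sqrt s$ from its first approach. This hit must occur after time $t$, so $X_t$ is within $4\sqrt s$ of $X[0,t-h]$. Both alternatives have vanishing probability, because points are polar for $B$.
\end{proof}

\section{Convergence of one branch}\label{S:one}

\begin{proposition}\label{P:one}
For fixed $s<t$, the curve $\LE(X^N[s,t])$ converges in probability to a simple curve. The limit is a measurable function of $(B_u)_{s\le u\le t}$ that does not depend on the coupling.
\end{proposition}

We will embed finite Markov chains in $X$ at every scale and compare their loop-erasures.

\subsection{Atoms}
Let $D$ be the complement of a closed ball, and start $X$ at $o\in D$. Constants will be uniform for $o$ in compact subsets of $D$.

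An {\em atom} with center $z$ and radius $\varrho\ge C/N$ has inner set $\Ba(z,\varrho)$ and outer set $\Ba(z,2\varrho)$. A {\em passage} begins when $X$ enters the inner set, at $y$ say, and ends when it next leaves the outer set, at $y'$ say. Let $\Pi(y,dy')$ be the exit distribution of the outer set. Using an independent uniform variable, {\em mark} the atom at the end of the passage with probability
\begin{equation}\label{mark}
\kappa_0\,\Pi(z,dy')/\Pi(y,dy').
\end{equation}
By the Harnack inequality, the constant $\kappa_0>0$ can be chosen so that this always lies in $[\kappa_0^2,1]$. Given that a passage is marked, its endpoint has law $\Pi(z,\cdot)$, independently of everything before the passage began. When $N<\infty$, we also allow a single vertex to be an atom. It is its own inner and outer set, and it is marked at the end of every visit.

Fix a small $\kappa>0$. A {\em system} of scale $\eps\ge1/N$ is a finite family of atoms such that:
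\begin{itemize}
\item the outer sets are disjoint and lie in $D$;
\item an atom with center $z$ has its outer set in $\Ba(z,\eps)$, and its inner set contains all states in $\Ba(z,\kappa\eps)$;
\item every point of $D$ is within $\eps/\kappa$ of a center.
\end{itemize}
We identify atoms with their centers. For a system $\cV$, the sequence consisting of $o$, the atoms marked up to time $\tau_D$, and finally $\partial$, is a Markov chain. Let $\gamma_\cV$ be its loop-erasure.

\begin{proposition}\label{P:compare}
If $\cV\subseteq\cV'$ are systems of scale $\eps$, then the Hausdorff distance satisfies
\[
\PP\{d_{\mathrm H}(\gamma_\cV,\gamma_{\cV'})>\eps^c\}\le C\eps^c .
\]
\end{proposition}

\begin{proof}
We may assume $\eps$ is small. Put $\ell:=\eps\log^2(1/\eps)$, and write $\lesssim$ for an inequality that holds up to a fixed power of $\log(1/\eps)$.

\step{Step 1 (Reduction to one atom)}
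Let $\cG$ be the event that the following hold.
\begin{itemize}
\item[(a)] The marks of $\cV$ cut $X[0,\tau_D]$ into stretches of diameter at most $\ell/2$.
\item[(b)] The conclusion of Lemma~\ref{L:thick} holds at every $x\in\cV'$, both for $(s,r)=(\eps^{0.9},\eps^{0.6})$ and for $(s,r)=(\eps^{0.4},\eps^{0.2})$.
\item[(c)] For dyadic $r\ge\ell$, every box with one side $Cr$ and the other sides $C\sqrt r$ meets $\lesssim r^{-1/2}$ of the dyadic $r$-cubes that are within distance $r$ of $X[0,\tau_D]$.
\end{itemize}
Then $\PP(\cG)\ge1-C\eps$. For (a), each successive displacement by $C\eps$ produces a mark or an exit from $D$ with conditional probability at least $c$, and the expected number of displacements is $O(\eps^{-2})$. For (b), take $K$ large. Condition (c) is automatic if $d=2$. If $d=3$, then by \eqref{hit2} the count for a fixed box has mean at most $Cr^{-1/2}$ from every starting point. By the strong Markov property it has an exponential tail on that scale, and it suffices to consider polynomially many slightly larger boxes.

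Let $Z=\Ba(y,R)$ be a test ball, with $y\in M$ and $0<R<1/10$. For $\cV\subseteq\cW\subseteq\cV'$, put
\[
\Piv(\cW,Z):=\sum_{v\in\cV'\setminus\cV}\PP\bigl(\cG,\ \gamma_\cW\cap Z=\emptyset,\ \gamma_{\cW\triangle\{v\}}\cap Z\ne\emptyset\bigr).
\]
We will show that, uniformly in $\cW$,
\begin{equation}\label{piv}
\iint\Piv(\cW,\Ba(y,R))\,dR\,dy\le C\eps^c.
\end{equation}

To see that this is enough, add the $n\le C\eps^{-d}$ atoms of $\cV'\setminus\cV$ in uniformly random order, obtaining $\cW_0,\dots,\cW_n$. The probability that $\cG$ holds and the status of $Z$ changes from $\cW_k$ to $\cW_{k+1}$ is at most
\[
\frac{\EE\Piv(\cW_k,Z)}{n-k}+\frac{\EE\Piv(\cW_{k+1},Z)}{k+1}.
\]
Summing over $k$ and integrating over $Z$ gives
\[
\EE\Bigl[1_\cG\int\bigl|\dist(y,\gamma_\cV)\wedge\tfrac1{10}-\dist(y,\gamma_{\cV'})\wedge\tfrac1{10}\bigr|\,dy\Bigr]\lesssim\eps^c.
\]
The integral is at least $c\,d_{\mathrm H}(\gamma_\cV,\gamma_{\cV'})^{d+1}$, so the proposition follows.

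To prove \eqref{piv}, fix a path $\gamma$ that misses $Z$ and is a possible value of $\gamma_\cW$ on $\cG$. We bound the terms of $\Piv(\cW,Z)$ conditionally on $\{\gamma_\cW=\gamma\}$.

\step{Step 2 (A pivotal atom forces two branches)}
On $\cG$, consecutive states of either chain are within distance $\ell$. Hence the last-exit trees for $\cW$ and $\cW\triangle\{v\}$ differ only in the arrows out of states in $\Ba(v,\ell)$. In particular, only those $v$ within $\ell$ of $\gamma$ contribute. Let $\eta$ be the part of $\gamma$ strictly before its first state in $\Ba(v,\ell)$. Both loop-erasures begin with $\eta$.

Suppose that $\dist(v,Z)\ge2r$, where $r\ge C\ell$, and that $\gamma_{\cW\triangle\{v\}}$ reaches $Z$. Let $x$ be its state just after its last visit to $\Ba(v,\ell)$ before reaching $Z$. Then $x\in\cW\cap\Ba(v,2\ell)$, and $x$ is visited after the last visit to $\eta$. Moreover, the branch from $x$ in the tree for $\cW$ reaches $Z$ before it meets $\gamma$.

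Decompose the chain at its last visit to $\eta$, and apply Lemma~\ref{L:two} with $K=\eta$, together with \eqref{schur}. The conditional probability that a given $x$ has these properties is
\[
\sum_\zeta\omega_\gamma(\zeta)\,h_\eta(w,x),
\]
where $\zeta$ ranges over self-avoiding paths from $x$ through $Z$ to a point $w\in\gamma$. This is at most the probability that the chain from $x$ reaches $Z$ before $\gamma$ and afterwards returns to $x$ before $\eta$. It is therefore at most
\begin{equation}\label{Esq}
\Es(x,r)\,\max_{z\in Z}h_\eta(z,x).
\end{equation}
Here $\Es(x,r)$ is the probability that $X$, started from a mark at $x$ and not stopped at $\tau_D$, reaches distance $r$ from $x$ before marking an atom of $\gamma$.

\step{Step 3 (Summing the escape probabilities)}
Let $C\ell\le r\le1/100$, let $Q$ be a cube of side $r$, and let $A$ be the set of atoms of $\cW\setminus\gamma$ in $Q$ that are within $3\ell$ of $\gamma$. We claim that
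\begin{equation}\label{cap}
\sum_{x\in A}\Es(x,r)\lesssim(r/\eps)^{d-2}.
\end{equation}
Start $X$ at the center of $Q$. Count $x\in A$ if it is marked before $X$ has moved $10r$ and if, after this first mark, $X$ reaches distance $r$ from $x$ before marking $\gamma$. By \eqref{hit1}, the expected count is $\gtrsim(\eps/r)^{d-2}\sum_A\Es(x,r)$.

From within $4\ell$ of $\gamma$, the chance of marking $\gamma$ before moving $C\ell$ is $\gtrsim1$, and a ball of radius $C\ell$ contains $\lesssim1$ atoms. So, outside an event of probability $\eps^{10}$, the first mark at any $x\in A$ is followed by marks at $\lesssim1$ distinct atoms of $A$ before the next mark on $\gamma$.

Divide time into stages in each of which $X$ moves $r/4$. Once a counted atom has received its first mark, $\gamma$ is not marked during the rest of that stage. Hence each stage contributes $\lesssim1$ to the count. The expected number of stages is bounded, which proves \eqref{cap}.

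\step{Step 4 (The return trip)}
Let $D'\supset D$ be the complement of a smaller concentric ball, and let $f(y)$ be the probability of hitting $\Ba(x,\eps)$ before $\tau_{D'}$ from $y$. The second factor in \eqref{Esq} is at most
\[
\sup_{|y-x|\ge r}f(y)\le C(\eps/r)^{d-2}.
\]
Each $x$ is associated with $\lesssim1$ atoms $v$. By \eqref{cap}, the atoms $v$ in one $r$-cube that are at distance at least $2r$ from $Z$ thus contribute $\lesssim1$ in total. We claim that they contribute $\lesssim\eps^{c_1}$, for some $c_1>0$, when $r\ge\eps^{0.1}$.

Suppose first that $|v-o|>\eps^{1/2}$. The polygonal line through $\eta$ crosses the annulus about $x$ with radii $\eps^{0.9}$ and $\eps^{0.6}$, so by (b) it is thick at $c\log(1/\eps)$ radii. Consider the Doob transform of $X$ by $f$, which is $X$ conditioned to hit $\Ba(x,\eps)$. By the Harnack inequality, $f$ varies by a bounded factor on each annulus in Lemma~\ref{L:second}. At each thick radius, therefore, the transformed process marks an atom of $\eta$ with conditional probability at least $c$. This improves the bound on the second factor in \eqref{Esq} by $\eps^{c_1}$.

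If $|v-o|\le\eps^{1/2}$, then $\gamma$ crosses the annulus about $x$ with radii $\eps^{0.4}$ and $\eps^{0.2}$. By (b) and Lemma~\ref{L:second}, $\Es(x,r)\le C\eps^{c_1}\Es(x,\eps^{0.4})$. The claim for these $v$ follows from \eqref{cap} at scale $\eps^{0.4}$.

\step{Step 5 (Atoms near the test ball)}
Let $n_r$ be the number of dyadic $r$-cubes that meet $\gamma$ and are within $Cr$ of $Z$. Group the atoms $v$ by their distance from $Z$, using the trivial bound $1$ for those within $C\ell$. For dyadic $r_0\in[\eps^{0.1},1/100]$, the conditional sum is
\[
\lesssim\eps^{c_1}r_0^{-d}+\sum_{\ell\le r\le r_0}n_r,
\]
where $r$ is dyadic. Taking $r_0$ to be a small power of $\eps$, we see that \eqref{piv} will follow from
\begin{equation}\label{nr}
\iint n_r\,1\{\gamma\cap\Ba(y,R)=\emptyset\}\,dR\,dy\lesssim r^{1/2}.
\end{equation}

Choose a point $q\in\gamma$ in each cube that meets $\gamma$. That cube is counted only for $R$ in an interval of length $Cr$, and only for $y$ in
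\[
E_q:=\{y:|y-q|\le\min(\dist(y,\gamma),\tfrac1{10})+Cr\}.
\]
Let $E_q'$ be $E_q$ shrunk by the factor $1/2$ about $q$. It suffices to show that each point lies in $\lesssim r^{-1/2}$ of the sets $E'_q$.

Suppose that $y\in E_q$ and that $y':=(y+q)/2$ also lies in $E'_{q'}$. Then $|y-q'|\ge|y-q|-Cr$ and $|y'-q'|\le\dist(y',\gamma)+Cr\le|y'-q|+Cr$. With $e:=y-q$ and $u:=q'-q$, squaring gives
\[
|u|^2-2e\cdot u\ge-Cr|e|,\qquad |u|^2-e\cdot u\le Cr(|e|+r).
\]
Hence $|u|^2$ and $|e\cdot u|$ are at most $Cr(|e|+r)$. All such $q'$ therefore lie in one box of the kind appearing in (c). This proves \eqref{nr}.
\end{proof}

\subsection{Proof of Proposition~\ref{P:one}}
Take $s=0$, and first stop at $\tau_D$. Let $\cV_k$ consist of the atoms of radius $2^{-k}/100$ centered at those points of $2^{-k}(\Z^d+(\frac12,\dots,\frac12))$ that are in $D$ and at distance at least $2^{-k}$ from $\partial D$. Round the centers to vertices if $N<\infty$. For large $k$, the union $\cV_k\cup\cV_{k+1}$ is a system, so Proposition~\ref{P:compare} compares $\gamma_{\cV_k}$ with $\gamma_{\cV_{k+1}}$.

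For Brownian motion, the Borel--Cantelli lemma shows that $\gamma_{\cV_k}$ converges almost surely in the Hausdorff distance. Given $B$, the marks of different levels are independent, and the limit is in their tail $\sigma$-field. By the zero-one law, the limit is a function of $B$.

For $N<\infty$, let $\cV$ be the last level whose atoms have radius at least $C/N$, and let $P$ consist of the vertices of $D$ outside its outer sets. The inclusions
\[
\cV\subseteq\cV\cup P\supseteq P\subseteq V_N\cap D
\]
are between systems of a scale comparable to $1/N$. Summing over levels, we find that $\LE(X^N[0,\tau_D])$ is within $C2^{-ck}$ of $\gamma_{\cV_k}$, except with probability $C2^{-ck}$.

Now fix $k$. Almost surely $B$ makes finitely many passages before $\tau_D$ and crosses each of the relevant spheres as soon as it reaches it. So the passages of $X^N$, with their endpoints, converge in probability to those of $B$.

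The probabilities \eqref{mark} converge too. Indeed, let $y'_N$ have law $\Pi_N(z,\cdot)$, and put $f_N(y):=\Pi_N(y,y'_N)/\Pi_N(z,y'_N)$. These functions are nonnegative and discrete harmonic, with $f_N(z)=1$. Along subsequences, $(f_N,y_N')$ thus converges in law, locally uniformly in $y$, to a pair $(f,y')$. Here $f=\int k(\cdot,\theta)\,m(d\theta)$, where $k$ is the Poisson kernel and $m$ is a random probability measure on the sphere. For continuous $\varphi$, the invariance principle gives $\EE[f(y)\varphi(y')]=\int k(y,\theta)\varphi(\theta)\,d\theta$. Uniqueness of the Poisson representation yields $\EE[\varphi(y')m(d\theta)]=\varphi(\theta)\,d\theta$, so $m=\delta_{y'}$, as required. By the Harnack inequality, the conclusion persists when the passage starts elsewhere in the inner set.

Use the same uniform variables to mark corresponding passages. The two chains at level $k$ then agree with probability tending to $1$. Hence $\LE(X^N[0,\tau_D])$ converges in probability, in the Hausdorff distance, to the function of $B$ found above.

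Next consider a fixed time $t$. Almost surely $B_t\notin B[0,t[$. Given $u<t$, there is therefore a domain $D$, from a fixed countable family, with $u<\tau_D<t$ and $B[0,u]\cap B[\tau_D,t]=\emptyset$. When the same holds for $X^N$, the paths $\LE(X[0,t])$ and $\LE(X[0,\tau_D])$ share their vertices with stamps at most $u$, and their other vertices lie in $X[u,t]$. Letting $u\uparrow t$ gives Hausdorff convergence at time $t$.

Finally, $X$ visits the vertices of its loop-erasure in order, so the curves $\LE(X^N[0,t])$ are tight in the Fr\'echet distance. By Lemma~\ref{L:quasi}, their limit points are simple. A simple curve is determined by its range and its starting point, and the proposition follows. \qed

\section{The tree at a fixed time}\label{S:fixed}

\subsection{Lengths}
Call a parametrized curve $\gamma$ {\em natural} if it is injective and if, away from its endpoints, the measures $c_*r^{\beta-d}1\{\dist(z,\gamma)\le r\}\,dz$ converge vaguely to its occupation measure as $r\downarrow0$. This is what we mean by parametrization by $c_*$ times Minkowski content. A natural curve is determined by its range and starting point. Sub-arcs of natural curves are natural, and so is a simple curve made of finitely many natural arcs. The property is preserved when space is scaled by $\lambda$ and time by $\lambda^\beta$.

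Let $\gamma_n$ be the loop-erasure of simple random walk on $\Z^d$ run from $0$ until it leaves the ball of radius $n$. We use two known results, and only for $n$ a power of $2$.
\begin{itemize}
\item[(L1)] The number of steps of $\gamma_n$, divided by $n^\beta$, is bounded in $L^p$ for every $p<\infty$. See \cite{BM,Law} for $d=2$ and \cite{Shi,LS1} for $d=3$.
\item[(L2)] For a suitable $c_*=c_*(d)$, the curve $n^{-1}\gamma_n$, run with time $n^{-\beta}$ per step, converges in law to a natural curve, for uniform convergence of paths and durations. See \cite{LV1,LV2} for $d=2$ and \cite{LS2,HLS} for $d=3$.
\end{itemize}

The next lemma transfers these results to the torus. In it, distances are in lattice units, and the precise lattice approximation of the ball is immaterial. We write $[x,y]$ for the path from $x$ to $y$ in the uniform spanning tree of $V_N$, and we use Wilson's algorithm and the transfer current theorem as in \cite[Chapter 4]{LP}.

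\begin{lemma}\label{L:ac}
Let $C\le n\le N/16$, $U:=\Ba(x,4n)$ and $y\notin U$. Let $\eta$ be the part of $[x,y]$ up to its first exit from $\Ba(x,n)$, and let $\eta^-$ be $\eta$ without its last edge.
\begin{itemize}
\item[(i)] The law of $\eta$ is at most $C$ times the corresponding law for loop-erased walk from $x$ to $U^c$.
\item[(ii)] Let $m<n$. Given $\eta$, the probability that $[x,y]$ returns to $\Ba(x,m)$ after leaving $U$ is at most
\[
C\max_{z\in\Ba(x,m)}\PP^z\{X\text{ leaves $U$ before hitting }\eta^-\}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix a value of $\eta$, with last edge $e$. Contract $\eta^-$ and run Wilson's algorithm from $y$. This shows that the probability of $\eta$ is
\begin{equation}\label{factor}
\PP\{\eta^-\text{ lies in the tree}\}\cdot\hm_y(e),
\end{equation}
where $\hm_y(e)$ is the probability that the walk from $y$ first enters $\eta^-$ along $e$. The same formula holds for the graph $U$ with its exterior wired to a single vertex $y$. We compare the factors in turn.

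Let $u_e(z)$ be the probability of entering $\eta^-$ along $e$ before leaving $U$, and let $u(z)$ be the probability of hitting $\eta^-$ at all before leaving $U$. Split the walk into attempts, each of which starts on entering $\Ba(x,2n)$ and ends on $\eta^-\cup U^c$. Then $\hm_y(e)=\sum_zw(z)u_e(z)$, where $w(z)$ is the expected number of attempts from $z$, and $\sum_zw(z)u(z)=1$. By the Harnack inequality,
\begin{equation}\label{hm}
\hm_y(e)\asymp u_e(z_0)/u(z_0)
\end{equation}
for a fixed $z_0$ at distance $2n$ from $x$. This holds in both graphs and for every $y\notin U$.

The first factor in \eqref{factor} is the determinant of the covariance matrix of the increments of the Gaussian free field along $\eta^-$. Call this matrix $Y$ on the torus and $Y_U$ in the wired ball. In $U$, the torus field is the sum of the Dirichlet field and an independent harmonic function $f$. Hence
\[
\log\frac{\det Y}{\det Y_U}\le\operatorname{tr}\bigl(Y_U^{-1}(Y-Y_U)\bigr)=\EE\,\mathcal E(f),
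\]
where $\mathcal E(f)$ is the least Dirichlet energy of a function that vanishes off $U$ and has the same increments as $f$ along $\eta^-$.

For an edge in $\Ba(x,3n)$, the variance of the increment of $f$ is the difference between the effective resistances of that edge in the two graphs. On the torus the resistance is less than $1/d$, by symmetry. In the wired ball it is $1/d-O(n^{-d})$, by the gradient estimate for harmonic functions applied to the difference between the Green functions of $\Z^d$ and $U$ (use the potential kernel if $d=2$). So the variance is $O(n^{-d})$, and $f(z)-f(x)$ has variance $O(n^{2-d})$ on $\Ba(x,3n)$. Test with $\chi\cdot(f-f(x))$, where $\chi$ is $1$ on $\Ba(x,n)$, vanishes off $\Ba(x,2n)$ and has gradient $O(1/n)$. This gives $\EE\,\mathcal E(f)\le C$ and proves (i).

For (ii), the walk from $y$ in Wilson's algorithm must visit $\Ba(x,m)$, then leave $U$, and only then enter $\eta^-$, along $e$. Apply the strong Markov property and \eqref{hm}.
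\end{proof}

We return to re-scaled units. The {\em size} of a path is the larger of its re-scaled length and its diameter in $M$. Since $\beta>1$, (L1) and Lemma~\ref{L:ac}(i) give the following for fixed vertices with $|x-y|\ge1/4$, small $\rho\ge1/N$ and any $K$:
\begin{equation}\label{size}
\PP\{[x,y]\text{ stopped on leaving }\Ba(x,\rho)\text{ has size}>C\rho\}\le C_K\rho^K.
\end{equation}
Let $A_k$ be a maximal $2^{-k}$-separated subset of $V_N$, so that $A_k=V_N$ once $2^{-k}<1/N$.

\begin{lemma}\label{L:net}
The following hold uniformly in $N$.
\begin{itemize}
\item[(i)] With probability at least $1-C2^{-k}$, every vertex is joined to the subtree spanned by $A_k$ by a path of size at most $C2^{-k/2}$.
\item[(ii)] For a fixed vertex $y$, with probability at least $1-Cr^c$, all paths $[z,y]$ with $z\in\Ba(y,r)$ have size at most $Cr^{1/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
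Fix $\theta\in\,]0,1/2[$ and put $\rho_j:=2^{-(1-\theta)j}$. Let $E$ be a ball of radius at most $1/100$, and let $y^*$ be a vertex at distance at least $1/3$ from its center. For large $j$, let $F_j$ be the subtree spanned by $y^*$ and the points of $A_j$ within $3\sum_{i\ge j}\rho_i$ of $E$.

Suppose $2^{-j}\ge1/N$. By Lemma~\ref{L:ac}(i) and Corollary~\ref{C:hit}(i) with $K$ large, the following holds at all of these points $x$, except with probability $C2^{-j}$. A walk from $\Ba(x,2^{-j})$ hits $F_j$ before leaving $\Ba(x,2^{-(1-\theta/2)j})$ with probability at least $1/2$. Given such an $F_j$, a walk from one of the points of $A_{j+1}$ that span $F_{j+1}$ moves $\rho_j$ without hitting $F_j$ with probability at most $\exp(-c2^{\theta j/2})$. By Wilson's algorithm and \eqref{size}, every vertex of $F_{j+1}$ is then joined to $F_j$ by a path of size at most $C\rho_j$, except with probability $C2^{-j}$. Summing over $j\ge k$, we find that with probability at least $1-C2^{-k}$,
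\begin{equation}\label{chain}
\text{every vertex of $E$ is joined to $F_k$ by a path of size at most }C\rho_k.
\end{equation}
Covering $M$ by finitely many balls $E$, each with its own $y^*\in A_k$, proves (i).

For (ii), we may assume that $r$ is small and $r\ge1/N$. Take $E=\Ba(y,r)$, and choose $k$ with $\rho_k\asymp r$. By Lemma~\ref{L:ac} and Corollary~\ref{C:hit}(i), there is $c_1>0$, not depending on $\theta$, such that each of the following has probability at least $1-Cr^{c_1}$:
\begin{itemize}
\item $[y,y^*]$ does not return to $\Ba(y,r^{1/2})$ after leaving $\Ba(y,4r^{1/4})$;
\item a given vertex within $Cr$ of $y$ is joined to $[y,y^*]$ inside $\Ba(y,r^{1/2})$.
\end{itemize}
At most $Cr^{-2\theta d}$ points of $A_k$ are used to span $F_k$. If $\theta$ is small, the second property therefore holds for all of them with probability at least $1-Cr^c$. Combining this with \eqref{chain} and \eqref{size} proves (ii).
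\end{proof}

\subsection{Assembling the tree}

\begin{proposition}\label{P:fixed}
Fix $t$. Let $\xi_0:=X_t$, and let $\xi_1,\xi_2,\dots$ be independent uniform points of $M$, rounded to vertices.
\begin{itemize}
\item[(i)] Each path $[\xi_i,\xi_j]$ of $T^N_t$, parametrized by length, converges in probability to a natural curve. In particular, $[\xi_i,\xi_0]$ converges to a curve $\Gamma_t(\xi_i)$, which is a function of $\xi_i$ and $(B_s)_{s\le t}$.
\item[(ii)] For $\eps>0$ there is $k$ such that, with probability at least $1-\eps$, every vertex is joined to the subtree spanned by $\xi_0,\dots,\xi_k$ by a path of size at most $\eps$.
\item[(iii)] The trees $T^N_t$ converge in probability in $\bT$. The limit $\cT_t$ and the conditional law $\nu_t$ of $\Gamma_t(\xi_1)$ given $B$ are measurable functions of each other.
\end{itemize}
\end{proposition}

\begin{proof}
The unrooted tree is uniform and independent of the i.i.d.\ sequence $\xi_0,\xi_1,\dots$. For (ii), choose a net by Lemma~\ref{L:net}(i), and join each of its points to a nearby $\xi_i$ by Lemma~\ref{L:net}(ii).

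\step{Step 1 (Shapes)}
Given $r>0$, there is a finite set of times before $t$ such that, with probability at least $1-r$, one of them satisfies $|B_q-\xi_1|<r/2$. These times can be taken as far in the past as we wish. By Lemma~\ref{L:net}(ii), with high probability $[\xi_1,\xi_0]$ and $\LE(X[q,t])$ differ only in initial parts of size $Cr^{1/4}$. Proposition~\ref{P:one} now shows that $[\xi_1,\xi_0]$ converges in probability as a curve, to a function of $\xi_1$ and $B$. The limit has no loop based at a point other than $\xi_1$. It has none at $\xi_1$ by Lemma~\ref{L:net}(ii), and so it is simple.

The path $[\xi_i,\xi_j]$ has the same law as $[\xi_1,\xi_0]$, so its limit points are also simple. Any limit of the vertex at which $[\xi_i,\xi_0]$ and $[\xi_j,\xi_0]$ merge is therefore the first point of $\Gamma_t(\xi_i)$ on $\Gamma_t(\xi_j)$. Hence $[\xi_i,\xi_j]$ converges in probability as a curve.

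\step{Step 2 (Lengths)}
To finish (i), it suffices to show that $\Gamma:=[\xi_1,\xi_0]$, parametrized by length, is tight and has only natural limit points. Fix a small $\rho$. On the event $|\xi_i-\xi_j|>9\rho$, the part of $[\xi_i,\xi_j]$ before it leaves $\Ba(\xi_i,\rho)$ has these two properties. This follows from (L2) and Lemma~\ref{L:ac}(i), with $n$ the power of $2$ in $[\rho N,2\rho N[$, on passing to subsequences along which $n/N$ converges. We will cover $\Gamma$, with high probability, by a bounded number of such initial parts.

An initial part of $[\xi_0,\xi_1]$ covers the end of $\Gamma$. For small $\rho$, the remainder of $\Gamma$ stays at distance more than $10\rho$ from $\xi_0$ with high probability. Cut this remainder at points $z_1=\xi_1,z_2,\dots$, each time it has moved $\rho/10$. The number of these points is tight.

Take $s$ very small, and then $k$ so large that each $z_l$ with $l\ge2$ is likely to be within $s$ of some $\xi_{i(l)}$ with $2\le i(l)\le k$. Apart from a small initial part, $\Gamma$ lies in $X[q,t]$, so Corollary~\ref{C:hit}(ii) applies to it. By Wilson's algorithm, the path from $\xi_{i(l)}$ to $\Gamma$ then has diameter at most $6\sqrt s$ with high probability. Since the limit of $\Gamma$ is simple, this path ends at a point that is close to $z_l$ along $\Gamma$. The part of $[\xi_{i(l)},\xi_0]$ before it moves $\rho$ therefore contains the arc of $\Gamma$ from $z_{l+1}$ to $z_{l+2}$. The corresponding part of $[\xi_1,\xi_0]$ contains the arc up to $z_3$. This is the required covering.

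\step{Step 3 (The whole tree)}
By (i), the subtree spanned by $\xi_0,\dots,\xi_k$, with the empirical measure of $\xi_1,\dots,\xi_k$, converges in probability in $\bT$. By (ii), the trees $T^N_t$ are tight. Empirical measures approximate the mass measure uniformly over a uniformly totally bounded family. So these subtrees approximate $T^N_t$ in probability as $k\to\infty$, uniformly in large $N$. Hence $T_t^N$ converges in probability.

The limit is obtained from the curves $\Gamma_t(\xi_i)$ by a fixed measurable procedure: glue them along their common parts, measure length by Minkowski content, complete, and take the limiting empirical measure. Given $B$, these curves are i.i.d.\ with law $\nu_t$. The limit does not depend on the $\xi_i$, because $T^N_t$ does not, and so it is a function of $\nu_t$. Conversely, the law of the embedded branch from a point sampled from the mass measure is a continuous function on $\bT$. Its value at $\cT_t$ is $\nu_t$.
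\end{proof}

\section{Convergence of the process}\label{S:tight}

In \cite{EPW} the root grows at unit speed. The next lemma is our substitute for this fact. Let $H(s,t)$ be the re-scaled height of the last-exit tree of $X[s,t]$, and put $H^*(u,h):=\sup_{u\le t\le u+h}H(u,t)$.

\begin{lemma}\label{L:height}
For all $t_0,\eps>0$,
\[
\lim_{h\downarrow0}\limsup_{N\to\infty}\PP\Bigl\{\max_{u\in h\Z\cap[0,t_0]}H^*(u,2h)>\eps\Bigr\}=0.
\]
\end{lemma}

\begin{proof}
The re-grafting rule gives
\begin{equation}\label{subadd}
H(s,t)\le H(s,u)+H(u,t),\qquad s\le u\le t.
\end{equation}
Let $m(h)$ be $N^{-\beta}$ plus the smallest median of $H^*(0,h)$. One jump of the walk raises the height by at most $N^{-\beta}$. Restarting each time the height exceeds the median, we obtain from \eqref{subadd} and the strong Markov property that
\begin{equation}\label{exptail}
\PP\{H^*(0,h)>j\,m(h)\}\le2^{-j},\qquad j\ge1.
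\end{equation}

For fixed $t\le h$, Doob's inequality shows that $X[0,t]\subseteq\Ba(X_t,h^{1/3})$ except with probability $Ch^{1/3}$. The root $X_t$ is independent of the unrooted tree, so Lemma~\ref{L:net}(ii) gives
\[
\PP\{H(0,t)>Ch^{1/12}\}\le Ch^{2a}
\]
for some $a\in\,]0,1[$. Apply this at the $O(h^{-a})$ multiples of $h^{1+a}$ in $[0,h]$, and use \eqref{subadd} and \eqref{exptail} between them. For small $h$ we obtain
\[
m(h)\le Ch^{1/12}+C\log(1/h)\,m(h^{1+a}).
\]

Iterate along $h_j:=h^{(1+a)^j}$ until $h_j\le1/N$. At that point $h_j\ge N^{-2}$, and counting jumps gives $m(h_j)\le CN^{1-\beta}$. The product of the first $j$ factors $C\log(1/h_i)$ is at most $\exp(C(\log\log(1/h_j))^2)$, which grows more slowly than any power of $1/h_j$. Since $\beta>1$, it follows that $\limsup_Nm(h)\le Ch^{1/13}$. Now use \eqref{exptail} with $j=\lceil\log^2h\rceil$ and a union bound.
\end{proof}

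\begin{proof}[Proof of Theorem~\ref{T:main}(i)]
We first prove tightness. Fix $t_0$ and $\eps$. Each choice below is made so that the stated property holds, for large $N$, with probability as close to $1$ as we wish.

Choose $h$ so that $H^*(u,2h)\le\eps$ and $\diam X[u,u+2h]\le\eps$ for all $u\in h\Z\cap[0,t_0]$. For each of these finitely many $u$, use Proposition~\ref{P:fixed}(ii) to choose a subtree $A\subseteq T_u$, spanned by the root and $k$ uniform points, to which every vertex is joined by a path of size at most $\eps$.

Let $t\in[u,u+2h]$ and $K_t:=X[u,t]$. By the re-grafting rule, a branch of $T_t$ follows $T_u$ until it meets $K_t$, and what remains has size at most $\eps$. So the metric $d_t$ of $T_t$ is within $2\eps$ of the pseudo-metric $\hat d_t$ obtained from $T_u$ by deleting the arrows out of $K_t$ and collapsing $K_t$ to a point.

\step{Step 1 (Compact containment)}
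There is a subset of $A$, of tight cardinality, that contains an ancestor within distance $2\eps$ of every vertex of $T_u$. Together with the root, this set is a $C\eps$-net of every $T_t$, $t\in[u,u+2h]$. Moreover, a path in $T_t$ consists of at most two paths of $T_u$ and a path of diameter at most $\eps$. The modulus of continuity of the embedding of $T_t$ is thus at most $\eps$ plus twice that of $T_u$. Using these facts along a sequence $\eps\downarrow0$ gives compact containment.

\step{Step 2 (No two large jumps in quick succession)}
For $i,j\ge1$, the path $[\xi_i,\xi_j]$ is independent of the root $X_u$, and its limit has Lebesgue measure zero. Hence, with high probability, $X_u$ is a leaf of $A$ and is not close to a branch point of $A$. Points are polar for $B$, so we can choose $\delta<\eps$ such that $X[u,u+2h]$ stays at distance more than $\delta$ from all branch points of $A$. By Proposition~\ref{P:fixed}(i), we can choose $s$ such that any two vertices of $A$ within distance $s$ in $M$ are joined by a path of size at most $\delta$. Finally, choose $h'\le h$ such that $X$ has diameter at most $s$ on each relevant time interval of length $h'$.

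Let $I\subseteq[u,u+2h]$ be an interval of length $h'$. The set $X(I)\cap A$ spans a possibly empty segment $J$ of $A$, which has size at most $\delta$ and contains no branch point. Let $\sigma$ be the first time in $I$ at which $X$ is in $A$.

On $\{t\in I:t<\sigma\}$, the set $K_t\cap A$ is constant, and hence so is $\hat d_t$ on $A$. On $\{t\in I:t\ge\sigma\}$, the set $K_t\cap A$ meets $J$ and changes only within $J$. A branch from $A\setminus J$ then either does not reach $J$, or enters $J$ at its top and is stopped inside it. So $\hat d_t$ varies by at most $2\delta$ on $A\setminus J$.

Put
\[
W:=(A\setminus J)\cup\{X_u\}\cup\{x\in V_N:|x-X_u|>3\eps\}.
\]
For $x$ in the last of these sets, the path from $x$ to $A$ in $T_u$ avoids $K_t\cup J$. Therefore, if $t,t'\in I$ are on the same side of $\sigma$, then $|d_t-d_{t'}|\le C\eps$ on $W$. The set $W$ has mass at least $1-C\eps$. In each of $T_t$ and $T_{t'}$, every vertex is joined to $W$, and the root to $X_u$, by a path of size at most $C\eps$. Hence $\Delta(T_t,T_{t'})\le C\eps$.

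Every interval of length $h'$ in $[0,t_0]$ lies in one of the intervals $[u,u+2h]$. We conclude that
\[
\Delta(T_{t_1},T_{t_2})\wedge\Delta(T_{t_2},T_{t_3})\le C\eps\quad\text{whenever }t_1\le t_2\le t_3\le t_1+h'.
\]
Also, the oscillation on $[0,h']$ is at most $C\eps$, because $\sigma=0$ for that interval. With Step 1, this gives tightness in the Skorohod topology; see \cite[Section 3.7]{EK} and \cite[Sections 12 and 16]{Bil}.

\smallskip
By Proposition~\ref{P:fixed}, any limit in law of the pairs $(T^N,T^{N'})$ as $N,N'\to\infty$ has equal coordinates. So $T^N$ converges in probability. The limit is stationary and c\`adl\`ag, and hence continuous in probability. At each fixed time it therefore agrees almost surely with the tree $\cT_t$ of Proposition~\ref{P:fixed}.
\end{proof}

\section{The Markov property and convergence to stationarity}\label{S:markov}

\begin{proof}[Proof of Theorem~\ref{T:main}(iii)]
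The first assertion is part of Proposition~\ref{P:fixed}. For the second, take $s=0$. Let $z_N$ be the first vertex in $X[0,t]$ on the branch of $T_0$ from $\xi$, and let $z$ be a joint subsequential limit. By the re-grafting rule, $\Gamma_0(\xi)$ and $\Gamma_t(\xi)$ agree up to $z$, and $\Gamma_t(\xi)$ lies in $B[0,t]$ from $z$ on.

Almost surely $\xi\notin B[0,t]$. Apart from an arbitrarily small initial part, the branch of $T_t$ agrees with $\LE(X[q,t])$ for some $q<0$, as in Step 1 of Proposition~\ref{P:fixed}. Apply Lemma~\ref{L:quasi} to that path, with $y$ the predecessor of $z_N$, whose stamp is at most $0$. It shows that $B[0,t]$ misses $\Gamma_t(\xi)$ strictly before $z$. Thus $z$ is the first point of $\Gamma_0(\xi)$ in $B[0,t]$, and $z_N\to z$ in probability.
\end{proof}

Part (iii) does not yet imply the Markov property. Nearby vertices of $X[0,t]$ can have very different branches, so the continuation from $z$ might depend on microscopic features of the old tree. The next lemma rules this out.

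\begin{lemma}\label{L:stable}
Let $\eta$ and $\eta'$ be deterministic self-avoiding paths in $V_N$ that end at $y$. Run $X$ from $y$ until an independent exponential time $\mathbf e$ of mean $1$. Let $a$ and $x$ be the first vertices of $\eta$ and $\eta'$, respectively, that lie in $X[0,\mathbf e]$, and let $w$ be the vertex where their branches in the last-exit tree merge. For fixed small $r>0$, the probability that $|a-x|\le\delta$ and that the paths from $a$ and from $x$ to $w$ both have diameter at least $3r$ tends to $0$ as $N\to\infty$ and then $\delta\downarrow0$, uniformly in $\eta$ and $\eta'$.
\end{lemma}

\begin{proof}
Apply Section~\ref{S:two} to the jump chain, killed at $\mathbf e$. By symmetry, we may consider only the case where $a$ is visited before $x$. Let $K_a$ be the part of $\eta$ before $a$, let $K'_x$ be the part of $\eta'$ before $x$, and put $K:=K_a\cup K_x'$. Let $\zeta$ be the branch from $a$, and $\zeta'$ the path from $x$ to $w$. By Lemma~\ref{L:two} and \eqref{schur}, given values of $a,x,\zeta,\zeta'$ have probability at most
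\[
h_{K_a}(y,a)\,\omega_{K_a}(\zeta)\cdot\omega_{K\cup\zeta}(\zeta')\,h_K(w,x).
\]
The product of the first two factors is the joint law of $a$ and $\zeta$, so it sums to $1$. Fix $a$ and $\zeta$, and put $U:=\Ba(a,r)$. The path $\zeta'$ must leave $U$. The sum over $x$ and $\zeta'$ of the last two factors is thus at most
\begin{equation}\label{loops}
\sum_{x\in\eta'\cap\Ba(a,\delta)}\ \sum_z\Pi_x(z)\,h_{K'_x}(z,x),
\end{equation}
where $\Pi_x(z)$ is the probability that the walk from $x$ leaves $U$ at $z$ without meeting $K'_x$.

Split the walk from $z$ into passages, each running from an entrance to $\Ba(a,\delta)$ until the next exit from $U$. Let $m(z,v)$ be the expected number of passages that start at $v$ before time $\mathbf e$. Then
\[
h_{K'_x}(z,x)\le\sum_vm(z,v)\,h_{K'_x\cup U^c}(v,x).
\]
Let $\Pi$ be the exit distribution of $U$. Decomposing one passage according to the first vertex of $\eta'$ that lies on it, and using the Harnack inequality, gives
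\[
\sum_xh_{K'_x\cup U^c}(v,x)\,\Pi_x(z)\le\Pi(v,z)\le C\,\Pi(a,z).
\]
So \eqref{loops} is at most $C\max_z\sum_vm(z,v)\le Cp/(1-p)$, where $p$ is the largest probability of hitting $\Ba(a,\delta)$ before $\mathbf e$ from outside $U$. Since points are polar, $p\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(ii)]
By stationarity, take $s=0$. Consider two copies of $((B_u)_{u\le0},\xi)$ that are conditionally independent given $\Gamma_0(\xi)$. They share $\xi$ and $B_0$. Continue both with the same independent Brownian increments, and call the resulting branches $\Gamma_t(\xi)$ and $\Gamma'_t(\xi)$.

Approximate by lattice walks that are at the vertex nearest $B_0$ at time $0$, coupling the increments of the two pasts and of the common future separately. The two lattice branches $\eta,\eta'$ from $\xi$ at time $0$ are then independent of the future increments, and both converge to $\Gamma_0(\xi)$.

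Run the future until an independent exponential time $\mathbf e$. By the proof of (iii), the vertices $a$ and $x$ of Lemma~\ref{L:stable} converge to the same point $z$, and $\Gamma_{\mathbf e}(\xi)$ and $\Gamma'_{\mathbf e}(\xi)$ agree up to $z$. By that lemma, the smaller of the diameters of the two paths to $w$ tends to $0$ in probability. So $w$ also converges to $z$. Both limit curves are simple, and the lattice branches agree after $w$. Hence $\Gamma_{\mathbf e}(\xi)=\Gamma'_{\mathbf e}(\xi)$ almost surely.

For almost every $t$, then, $\Gamma_t(\xi)$ and $\Gamma_t'(\xi)$ are almost surely equal. They are also conditionally i.i.d.\ given $\Gamma_0(\xi)$ and $(B_u-B_0)_{0\le u\le t}$. So $\Gamma_t(\xi)$ is a measurable function of these two objects, and $\nu_t$ is a measurable function of $\nu_0$ and $(B_u-B_0)_{0\le u\le t}$. By Proposition~\ref{P:fixed}(iii), $\cT_t$ is a measurable function of $\cT_0$ and these increments. This extends to every $t$ by approximating from below and using continuity in probability.

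The increments are independent of $(B_u)_{u\le0}$, so $\cT$ is Markov with respect to the filtration of $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(iv)]
The subtree $S_t$ contains the ancestors of each of its vertices. Let $A\subseteq T_t$ be spanned by the root and $\xi_1,\dots,\xi_k$, as in Proposition~\ref{P:fixed}(ii). Every vertex of $S_t$ is then joined to $A\cap S_t$ by a path of size at most $\eps$. The tree $A\cap S_t$ is spanned by the root and the vertices $z_N$ associated with $\xi_1,\dots,\xi_k$ in the proof of (iii), and these converge in probability. So $S^N_t$ converges in probability for each $t$.

Compact containment is inherited from $T^N$. Step 2 of the tightness proof applies with $W$ replaced by $((A\cap S_u)\setminus J)\cup\{X_u\}$, and no mass estimate is needed. Hence $S^N$ converges in probability in the Skorohod topology.

Finally, fix $\eps>0$, a net as in Lemma~\ref{L:net}(i), and a small $r$. When $t$ is large, $X[0,t]$ is likely to come within $r$ of every point of the net. By both parts of Lemma~\ref{L:net}, $S^N_t$ is then $\eps$-dense in $T^N_t$ with high probability, uniformly in large $N$. Letting $N\to\infty$ completes the proof.
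\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M. Aizenman and A. Burchard, {\em H\"older regularity and dimension bounds for random curves}, Duke Math. J. 99 (1999).
\bibitem{Ald} D. Aldous, {\em The random walk construction of uniform spanning trees and uniform labelled trees}, SIAM J. Discrete Math. 3 (1990).
\bibitem{ACHS} O. Angel, D. A. Croydon, S. Hern\'andez-Torres and D. Shiraishi, {\em Scaling limits of the three-dimensional uniform spanning tree and associated random walk}, Ann. Probab. 49 (2021).
\bibitem{ABW} O. Angtuncio Hern\'andez, G. Berzunza Ojeda and A. Winter, {\em Scaling limit of the Aldous--Broder chain on regular graphs: the transient regime}, arXiv:2502.06680.
\bibitem{ANS} E. Archer, A. Nachmias and M. Shalev, {\em The GHP scaling limit of uniform spanning trees in high dimensions}, arXiv:2112.01203.
\bibitem{BCK} M. T. Barlow, D. A. Croydon and T. Kumagai, {\em Subsequential scaling limits of simple random walk on the two-dimensional uniform spanning tree}, Ann. Probab. 45 (2017).
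\bibitem{BM} M. T. Barlow and R. Masson, {\em Exponential tail bounds for loop-erased random walk in two dimensions}, Ann. Probab. 38 (2010).
\bibitem{BS} N. Berestycki and I. Sauzedde, {\em Brownian paths as loop-decorated SLEs}, arXiv:2602.04673.
\bibitem{Bil} P. Billingsley, {\em Convergence of Probability Measures}, 2nd ed., Wiley, 1999.
\bibitem{Bro} A. Broder, {\em Generating random spanning trees}, Proc. 30th FOCS, 1989.
\bibitem{CLS} G. Cai, X. Li and D. Shiraishi, {\em Characterization and scaling limit of three-dimensional loop-erased random walk and random-walk loop-catchers}, arXiv:2610.12047.
\bibitem{Cao} S. Cao, {\em Scaling limits of loop-erased Markov chains on resistance spaces via a partial loop-erasing procedure}, arXiv:2201.08899.
\bibitem{EK} S. N. Ethier and T. G. Kurtz, {\em Markov Processes: Characterization and Convergence}, Wiley, 1986.
\bibitem{EPW} S. N. Evans, J. Pitman and A. Winter, {\em Rayleigh processes, real trees, and root growth with re-grafting}, Probab. Theory Related Fields 134 (2006).
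\bibitem{HLS} S. Hern\'andez-Torres, X. Li and D. Shiraishi, {\em Sharp one-point estimates and Minkowski content for the scaling limit of three-dimensional loop-erased random walk}, arXiv:2403.07256.
\bibitem{HS} N. Holden and X. Sun, {\em SLE as a mating of trees in Euclidean geometry}, Comm. Math. Phys. 364 (2018).
\bibitem{Koz} G. Kozma, {\em The scaling limit of loop-erased random walk in three dimensions}, Acta Math. 199 (2007).
\bibitem{Law} G. F. Lawler, {\em The probability that planar loop-erased random walk uses a given edge}, Electron. Commun. Probab. 19 (2014).
\bibitem{LL} G. F. Lawler and V. Limic, {\em Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, {\em Conformal invariance of planar loop-erased random walks and uniform spanning trees}, Ann. Probab. 32 (2004).
\bibitem{LV1} G. F. Lawler and F. Viklund, {\em Convergence of loop-erased random walk in the natural parameterization}, Duke Math. J. 170 (2021).
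\bibitem{LV2} G. F. Lawler and F. Viklund, {\em Convergence of radial loop-erased random walk in the natural parametrization}, arXiv:1703.03729.
\bibitem{LS1} X. Li and D. Shiraishi, {\em One-point function estimates for loop-erased random walk in three dimensions}, Electron. J. Probab. 24 (2019).
\bibitem{LS2} X. Li and D. Shiraishi, {\em Convergence of three-dimensional loop-erased random walk in the natural parametrization}, arXiv:1811.11685.
\bibitem{LP} R. Lyons and Y. Peres, {\em Probability on Trees and Networks}, Cambridge University Press, 2016.
\bibitem{Num} E. Nummelin, {\em A splitting technique for Harris recurrent Markov chains}, Z. Wahrsch. Verw. Gebiete 43 (1978).
\bibitem{PR} Y. Peres and D. Revelle, {\em Scaling limits of the uniform spanning tree and loop-erased random walk on finite graphs}, arXiv:math/0410430.
\bibitem{SS} A. Sapozhnikov and D. Shiraishi, {\em On Brownian motion, simple paths, and loops}, Probab. Theory Related Fields 172 (2018).
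\bibitem{Sch} O. Schramm, {\em Scaling limits of loop-erased random walks and uniform spanning trees}, Israel J. Math. 118 (2000).
\bibitem{Schw} J. Schweinsberg, {\em Loop-erased random walk on finite graphs and the Rayleigh process}, J. Theoret. Probab. 21 (2008).
\bibitem{Shi} D. Shiraishi, {\em Growth exponent for loop-erased random walk in three dimensions}, Ann. Probab. 46 (2018).
\bibitem{Zhan} D. Zhan, {\em Loop-erasure of plane Brownian motion}, arXiv:1001.3189.
\end{thebibliography}

\end{document}
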